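\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Spann}{span}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SL}{SL}
\renewcommand{\Re}{\operatorname{Re}}
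\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On Langlands' functional equations for cuspidal\\
Eisenstein series on Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Langlands proved that the Eisenstein series induced from cusp forms on Levi
subgroups of a reductive group continue meromorphically and satisfy functional
equations. We prove this for split symmetrizable Kac--Moody groups over number
fields, for every parabolic subgroup with finite-dimensional Levi factor and for
cusp forms of arbitrary level. The series extend to the tube over an explicit
convex cone. This cone contains all parameters in the open Tits cone, and it can
be the whole parameter space. In place of spectral theory, we use the convex
geometry of Weyl group orbits.
\end{abstract}

\section*{Introduction}

Let $G$ be a split Kac--Moody group over a number field $F$, with symmetrizable
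Cartan matrix, simple roots $(\alpha_i)_{i\in I}$ and Weyl group $\cW$. We write
$H\colon G(\A)\to\fa$ for the logarithmic Iwasawa projection. A subset
$J\subseteq I$ is called {\it spherical} if it generates a finite subgroup of
$\cW$. The parabolic subgroup $P_J$ then has a reductive Levi factor $M_J$, and a
cusp form $\varphi$ on $M_J$ gives rise to the {\it Eisenstein series}
\begin{equation}\label{eq:eis}
E(\varphi,\nu,g)=\sum_{\gamma\in P_J(F)\backslash G(F)}
\varphi(\gamma g)\,e^{(\nu+\rho-\rho_J)(H(\gamma g))}.
\end{equation}
Here $\nu$ is a complex linear functional vanishing on the coroots of $M_J$. For
finite $\cW$, Langlands' theorem provides the meromorphic continuation of
\eqref{eq:eis} in $\nu$, and functional equations relating associate parabolic
subgroups (\cite{La76,MW95}). To extend this theorem to infinite $\cW$ is a basic
problem of the theory. It is not known how to adapt the spectral methods of the
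classical proof (cf.\ \cite[\S1]{GMP17}).

For loop groups, Garland proved convergence (\cite{Ga06}; see \cite{Li15} for
number fields) and obtained a continuation for Borel and maximal parabolic
subgroups from Maass--Selberg relations (\cite{Ga07}; see the account in
\cite{GMP17}). Garland, Miller and Patnaik showed that the series induced from
spherical cusp forms on the underlying Chevalley group are entire (\cite{GMP17};
cf.\ \cite{BK13} for function fields). Less is known beyond the affine case.
Carbone, Garland, Lee, Liu and Miller proved convergence almost everywhere, and
everywhere under a combinatorial hypothesis; they point out that convergence and
continuation remain open for $E_{10}$ and $E_{11}$ (\cite{CGLLM}; cf.\
\cite{LLO22} for convergence over function fields). Carbone, Lee and Liu showed
that the unramified series are entire for maximal parabolic subgroups with their
``Property RD'' (\cite{CLL20}). We know of no continuation theorem for the
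parabolic subgroups between the minimal and the maximal ones. There, cusp forms
and infinitely many intertwining operators can be present at the same time.

To state our result, let $V\subseteq\fa$ be the span of the simple coroots, $V_+$
the cone they generate, and $(\cdot,\cdot)$ the invariant form. We put
\[ Z:=\{x\in V: \cW x\subseteq V_+\},\qquad Z_0:=\{x\in Z:(x,x)=0\}.\]
Let $\fa_J\subseteq\fa$ be the subspace on which the roots of $M_J$ vanish, and
$\fa_J^*\subseteq\fa^*$ the annihilator of the coroots of $M_J$. Our domain is
the open convex cone
\begin{equation}\label{eq:omega}
\Omega_J:=\{\nu\in\fa_J^*:\ \nu(x)>0 \mbox{ for all } 0\neq x\in Z_0\cap\fa_J\}.
\end{equation}
Our main result (Theorem~\ref{thm:main}) asserts that, for every spherical $J$
and every $g$ with $H(g)$ in the open Tits cone, {\it the series
\eqref{eq:eis} extends meromorphically to the tube over $\Omega_J$ and satisfies
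Langlands' functional equations.} The cone $\Omega_J$ contains all elements of
$\fa_J^*$ in the open dual Tits cone, and it may be much larger
(Example~\ref{ex:all}). The theorem covers $E_9$, $E_{10}$ and $E_{11}$. It
requires neither genericity of $\varphi$ nor any conjecture on $L$-functions.

Our starting point is the convexity theorem of Hofmann and Neeb (\cite{HN12}),
according to which the position of an orbit in the Tits cone relative to one of
its points is governed by single reflections. We apply it, and the underlying
principle of improving a point by one reflection at a time, to the arithmetic
orbit $H(G(F)g)$. The series \eqref{eq:eis} is the Laplace transform of a
measure, and we estimate this measure separately in each direction $y$ of
$V\cap\fa_J$. There are three cases:
\begin{description}
\item[\rm(D1)] $y\notin Z$. Then finitely many functional equations of reductive
Levi subgroups move $y$ out of $V_+$, where the measure is negligible.
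\item[\rm(D2)] $y\in Z$ and $(y,y)<0$. Then the arithmetic orbit avoids the
direction $y$.
\item[\rm(D3)] $y\in Z_0$. Then the measure grows subexponentially in the
direction $y$.
\end{description}
Arguments of type (D1) are familiar from the use of Bochner's tube theorem for
Eisenstein series and multiple Dirichlet series (cf.\ \cite{La76,LZ12}). For
infinite $\cW$ they only reach the convex hull of the translates of the region of
convergence. The step beyond this hull comes from (D2) and (D3). Both rest on a
uniform positivity property of inversion sets (Proposition~\ref{prop:copos}).

{\bf Structure of this paper:} Section~\ref{sec:1} contains what we need on Weyl
group orbits. In Section~\ref{sec:2} we locate the arithmetic orbit and count its
points. In Section~\ref{sec:3} we combine this with the results of Langlands and
M\"uller on maximal parabolic subgroups of reductive groups to prove the main
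theorem.

{\bf Notation:} The {\it tube} over a subset $O$ of a real vector space is the set
of complex vectors with real part in $O$. For $x=\sum_i x_i\check\alpha_i\in V$ we
put $|x|:=\sum_i|x_i|$. The letters $c,C$ denote positive constants. They may
depend on $G$, $g$ and other fixed data, but not on $w$, $\gamma$ or $\varphi$.

\tableofcontents

\section{Convex geometry of Weyl group orbits}\label{sec:1}

In this section we derive the facts on root systems that are responsible for the
three cases (D1)--(D3).

\subsection{The convexity theorem}

We fix a symmetrizable generalized Cartan matrix of size $r=|I|$ and a real
realization by linearly independent $\check\alpha_i\in\fa$ and linearly
independent $\alpha_i\in\fa^*$ (\cite{Ka90}). The simple reflections are denoted
$s_i$. By a {\it root} we always mean a real root. For $w\in\cW$, let $\Delta_w$
be the set of the $\ell(w)$ roots $\beta>0$ with $w\beta<0$, and $\check\Delta_w$
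the set of their coroots. We choose $\omega_i\in\fa^*$ and $\check\rho\in\fa$ with
$\omega_i(\check\alpha_j)=\delta_{ij}$ and $\alpha_i(\check\rho)=1$, and put
$\rho:=\sum_i\omega_i$.

For each root $\beta$, the functional $(\check\beta,\cdot)$ is a positive multiple
of $\beta$. We scale the form so that it is integral on coroots. Note that
$(\check\beta,\check\beta)$ takes only finitely many values.

The actions of $\cW$ on $\fa$ and $\fa^*$ are linear Coxeter systems in the sense
of \cite{Vin71}. Their Tits cones $\cT$ and $\cT^*$ are convex. They consist of
the elements that pair negatively with only finitely many positive roots, resp.,
coroots (\cite[Prop.~3.12]{Ka90}). We write $\cT^0$ for the interior of $\cT$.

\begin{thm}[{\cite[\S2.2]{HN12}}]\label{thm:conv}
For $H\in\cT$ we have $\cW H\subseteq H-\cone\{\check\beta:\beta(H)>0\}$. In
particular, if $H^+$ denotes the dominant element of $\cW H$, then
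$\cW H\subseteq H^+-V_+$.
\end{thm}

For realizations of Cartan matrices, the second inclusion is classical
(\cite[Prop.~3.12]{Ka90}, \cite{Lo80}). The following consequence is a variant of
Looijenga's lemma (cf.\ \cite[\S3]{CGLLM}). We put
\[ D_w:=1+|\check\rho-w\check\rho|=1+\sum_{\beta\in\Delta_w}\hgt(\beta).\]

\begin{lem}\label{lem:sum}
If $H\in\cT^0$ and $\lambda(\check\alpha_i)>0$ for all $i$, then
\[ \sum_{w\in\cW}(2D_w)^{a\ell(w)}e^{\lambda(wH)}<\infty
\quad\mbox{ for every }a>0.\]
\end{lem}

\begin{proof}
Choose $\delta>0$ with $H-\delta\check\rho\in\cT$. By Theorem~\ref{thm:conv},
$\lambda$ is bounded above on the orbit of this element. Since
$\check\rho-w\check\rho\in V_+$, it follows that $\lambda(wH)\le C-cD_w$.

There are at most $(h+1)^r$ positive roots of height at most $h$, so that
$\ell(w)\le(h+1)^r+D_w/h$. With $h=D_w^{1/(r+1)}$ we obtain
$\ell(w)\log(2D_w)=o(D_w)$. Finally, $w$ is determined by the integral vector
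$\check\rho-w\check\rho$, so that at most $n^r$ elements satisfy $D_w\le n$.
\end{proof}

\begin{rem}
For strictly dominant $v$, the cone $-Z$ is the recession cone of
$\bigcap_w w(v-V_+)$, which by Theorem~\ref{thm:conv} contains $\conv(\cW v)$.
The cone $Z$ is known as the closed imaginary cone (cf.\ \cite{Dy19}). Every
element of $\cT^*$ is non-negative on $Z$. Hence the interior points of $\cT^*$
are positive on $Z\setminus\{0\}$, and those in $\fa_J^*$ belong to $\Omega_J$.
\end{rem}

\begin{lem}\label{lem:neg}
For $x\in Z$ we have $(x,x)\le0$.
\end{lem}

\begin{proof}
Let $x'$ minimize $\rho$ on the closure of $\cW x$, which is contained in $V_+$.
From $\rho(s_ix')\ge\rho(x')$ we get $\alpha_i(x')\le0$ for all $i$. As
$x'\in V_+$, this implies $(x,x)=(x',x')\le0$.
\end{proof}

\subsection{Chains of spherical subsets}

For spherical $J$, let $\cW_J$ be the corresponding finite group, $w_J$ its
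longest element, and $\rho_J$ half the sum of its positive roots. Averaging over
$\cW_J$ defines the projection $\pi_J\colon\fa\to\fa_J$ along
$\Spann\{\check\alpha_j:j\in J\}$. We put $Y_J:=V\cap\fa_J=\pi_J(V)$.

\begin{defn}[cf.\ \cite{De82,BH99}]
Let $k\notin J$ be such that $L:=J\cup\{k\}$ is spherical. Then $\sigma:=w_Lw_J$
maps the simple roots in $J$ onto those in a subset $J'=L\setminus\{k'\}$. We
call $\sigma\colon J\to J'$ an {\it elementary move}. A {\it chain} $\bc$ starting
in $J$ is a possibly empty sequence of elementary moves
$\sigma_n\colon J_{n-1}\to J_n$, $n=1,\ldots,m$, with $J_0=J$. We put
$w_\bc:=\sigma_m\cdots\sigma_1$.
\end{defn}

Clearly $\sigma Y_J=Y_{J'}$ and $\sigma\Omega_J=\Omega_{J'}$. The next proposition
shows that chains suffice to decide whether the orbit of an element of $Y_J$
leaves $V_+$.

\begin{prop}\label{prop:chain}
If $y\in Y_J\setminus Z$, then there exists a chain $\bc$ starting in $J$ with
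$w_\bc y\notin V_+$.
\end{prop}

\begin{proof}
As $y\notin Z$, some $\lambda\in\cW\omega_i\subseteq\cT^*$ satisfies
$\lambda(y)<0$. Its average $\nu$ over $\cW_J$ lies in $\cT^*\cap\fa_J^*$ and
satisfies $\nu(y)=\lambda(y)<0$. It therefore suffices to find a chain for which
$w_\bc\nu$ is dominant.

We argue by induction on the number of positive coroots on which $\nu$ is
negative. Suppose that $\nu(\check\alpha_k)<0$. Then $k\notin J$, and $\nu$ is
negative on each positive coroot of $L=J\cup\{k\}$ that is not a coroot of $J$.
Hence there are only finitely many of these, and $L$ is spherical. The elementary
move $\sigma=w_Lw_J$ permutes the positive coroots outside $L$, and $\sigma\nu$ is
non-negative on the positive coroots of $L$. So the number in question is smaller
for $\sigma\nu\in\cT^*\cap\fa_{J'}^*$.
\end{proof}

\subsection{Positivity on inversion sets}

\begin{prop}\label{prop:copos}
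There exists a $c>0$ such that, for all $w\in\cW$ and all $b_\beta\ge0$,
\[ y=\sum_{\beta\in\Delta_w}b_\beta\check\beta\quad\mbox{ satisfies }\quad
(y,y)\ge c\Big(\sum_{\beta\in\Delta_w}b_\beta\Big)^2.\]
\end{prop}

\begin{proof}
Let $w\ne1$ and let $m$ be the minimum of $(y,y)$ on $\conv(\check\Delta_w)$. We
write a minimizer as a convex combination $y=\sum_{v\in\Psi}b_vv$, with
$\Psi\subseteq\check\Delta_w$ as small as possible. Then all $b_v$ are positive,
and the first order condition for the minimum reads
\begin{equation}\label{eq:lag}
(y,v)=m\quad\mbox{ for }\quad v\in\Psi.
\end{equation}

First we show that $m>0$. Let $v^*$ be an element of maximal height in the finite
set $\check\Delta_w\cap\cone(\Psi)$. If $(v^*,v)<0$ for some $v\in\Psi$, then the
reflection in $v$ maps $v^*$ to a coroot $v^*+nv$ with $n>0$. This coroot lies in
the same set and has larger height, which is impossible. Hence $(v^*,v)\ge0$ for
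all $v\in\Psi$. These numbers do not all vanish because $v^*\in\cone(\Psi)$ and
$(v^*,v^*)>0$. Thus $(y,v^*)>0$. By \eqref{eq:lag}, $(y,v^*)$ is a positive
multiple of $m$, so that $m>0$.

Next, let $z=\sum_{v\in\Psi}z_vv$, where the $z_v$ have sum $0$ and do not all
vanish. Then $(y,z)=0$ by \eqref{eq:lag}, and $(z,z)\ge0$ because $y$ is a
minimizer. If $(z,z)=0$, then some $y+tz$ is a minimizer involving fewer elements
of $\Psi$. Therefore $(z,z)>0$. Together with $m>0$, this shows that the Gram
matrix of $\Psi$ is positive definite. In particular $|\Psi|\le r$. There are only
finitely many positive definite integral matrices of bounded size with bounded
diagonal, and the Gram matrix determines $m$. Hence $m$ takes only finitely many
values, all of them positive.
\end{proof}

\section{A convexity theorem for arithmetic orbits}\label{sec:2}

We now turn from Weyl group orbits to the sets $H(G(F)g)$. We first determine
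where they lie and then estimate how many points they have.

\subsection{Kac--Moody groups}

Let $G$ be Tits' group functor for a simply connected root datum whose
cocharacter lattice is a lattice in $\fa$. It comes with a torus $T$, a Borel
subgroup $B=TU$ and homomorphisms $\phi_i\colon\SL_2\to G$. We write $x_i(t)$ and
$\dot s_i$ for the images under $\phi_i$ of
$\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

For each $w\in\cW$ we fix a reduced expression $w=s_{i_1}\cdots s_{i_\ell}$. We
put $\dot w_j:=\dot s_{i_{j+1}}\cdots\dot s_{i_\ell}$, with image $w_j$ in $\cW$,
and $\beta_j:=w_j^{-1}\alpha_{i_j}$. Then $\Delta_w=\{\beta_1,\ldots,\beta_\ell\}$.
For $t=(t_1,\ldots,t_\ell)$, let
\[ X_j(t):=\dot s_{i_{j+1}}x_{i_{j+1}}(t_{j+1})\cdots
\dot s_{i_\ell}x_{i_\ell}(t_\ell).\]
Then $X_0(t)=\dot w_0\,n(t)$, where
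\[ n(t):=\exp(t_1e_{\beta_1})\cdots\exp(t_\ell e_{\beta_\ell}),\qquad
e_{\beta_j}:=\mathrm{Ad}(\dot w_j^{-1})e_{i_j},\]
and the $e_i$ are the Chevalley generators. We use the following standard facts
over fields of characteristic zero (\cite{Ti87,Ma18}):
\begin{description}
\item[\rm(G1)] $U$ is the semidirect product of the image of $x_i$ and a normal
subgroup $U_i$ which is normalized by $\phi_i(\SL_2)$.
\item[\rm(G2)] The elements $X_0(t)$, for all $w$ and $t$, form a system of
representatives of $B\backslash G$.
\item[\rm(G3)] For spherical $J$ we have $P_J=M_J\ltimes U_J$, where $M_J$ is the
split reductive group generated by $T$ and the $\phi_j(\SL_2)$, $j\in J$.
\end{description}

For a place $v$ of $F$, let $K_v$ be generated by the maximal compact subgroup of
$T(F_v)$ and the images under the $\phi_i$ of the standard maximal compact
subgroup of $\SL_2(F_v)$. By (G2) and the case of $\SL_2$, we have
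$G(F_v)=U(F_v)T(F_v)K_v$.

For a dominant character $\mu$ of $T$, the integrable highest weight module
$L(\mu)$ over $F_v$ carries a $K_v$-invariant norm. At finite places it comes from
the Kostant lattice. At infinite places it comes from the positive definite
contravariant form (\cite[Thm.~11.7]{Ka90}), and we square it if $v$ is complex.
For a highest weight vector $v_\mu$ of norm $1$ we have
$\|(uak)^{-1}v_\mu\|_v=|\mu(a)|_v^{-1}$. Hence there is a well-defined map
$H_v\colon G(F_v)\to\fa$ with
\begin{equation}\label{eq:norm}
\mu(H_v(uak))=\log|\mu(a)|_v,\qquad \|g^{-1}v_\mu\|_v=e^{-\mu(H_v(g))}.
\end{equation}
Let $G(\A)$ be the restricted product of the $G(F_v)$ with respect to the $K_v$.
We put $K:=\prod_vK_v=K_\infty K_f$ and $H:=\sum_vH_v$. By the product formula,
$H$ is left invariant under $B(F)$.

\subsection{The location of the orbit}

Let $g=x_i(\xi)u'ak\in G(\A)$ with $u'\in U_i(\A)$, and let $t\in\A$. By (G1) and
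a computation in $\SL_2$,
\begin{equation}\label{eq:rank1}
H(\dot s_ix_i(t)g)=s_iH(g)-b\,\check\alpha_i,\qquad
b=\log\big\|\big(1,\alpha_i(a)^{-1}(t+\xi)\big)\big\|\ge0,
\end{equation}
where $\|\cdot\|$ is the product of the standard local norms on $F_v^2$. For
$t\in\A^\ell$ we may therefore define numbers $b_j(t,g)\ge0$ by
\begin{equation}\label{eq:bj}
H(X_{j-1}(t)g)=s_{i_j}H(X_j(t)g)-b_j(t,g)\check\alpha_{i_j}.
\end{equation}
By induction,
\begin{equation}\label{eq:cone}
H(X_0(t)g)=w\Big(H(g)+\sum_{j=1}^\ell b_j(t,g)\check\beta_j\Big).
\end{equation}

\begin{defn}
From now on we fix $g\in G(\A)$ with $H_0:=H(g)\in\cT^0$, and we write $H^+$ for
the dominant element of $\cW H_0$. For $\gamma\in B(F)X_0(q)$, $q\in F^\ell$, we
put
\[ x_\gamma:=H^+-H(\gamma g)\quad\mbox{ and }\quad b_\gamma:=\sum_jb_j(q,g).\]
\end{defn}

\begin{thm}\label{thm:loc}
For all $\gamma\in G(F)$ we have
\[ x_\gamma\in V_+\quad\mbox{ and }\quad
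(x_\gamma,x_\gamma)\ge c\,b_\gamma^2-C.\]
\end{thm}

\begin{proof}
Since $w\check\beta_j\in-V_+$, formula \eqref{eq:cone} and Theorem~\ref{thm:conv}
yield $H(\gamma g)\in wH_0-V_+\subseteq H^+-V_+$.

As $H_0\in\cT$, the numbers $(H_0,\check\beta)$, $\beta>0$, are bounded below. By
\eqref{eq:cone} and Proposition~\ref{prop:copos}, $H':=H(\gamma g)$ satisfies
\[ (H',H')\ge(H_0,H_0)-Cb_\gamma+c\,b_\gamma^2.\]
The second assertion now follows, with new constants, from
\[ (x_\gamma,x_\gamma)=(H',H')+2(H^+,x_\gamma)-(H^+,H^+)\]
and $(H^+,x_\gamma)\ge0$.
\end{proof}

\subsection{Counting points in the orbit}

Following Godement's classical argument, we compare sums with integrals. We do
this on each Bruhat cell separately, and the following lemma makes it possible.

\begin{lem}\label{lem:tri}
Let $u\in U(F_v)$ and $q,p\in F_v^\ell$. Then there exists a $t\in F_v^\ell$ with
\[ X_j(q)\,u\,n(p)\in U(F_v)X_j(t)\quad\mbox{ for }\quad j=0,\ldots,\ell.\]
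For each $j$, the difference $t_j-q_j-p_j$ is a polynomial in those $q_k,p_k$ for
which $\hgt\beta_k<\hgt\beta_j$. Its coefficients depend only on $u$, and for
$u=1$ they are rational numbers independent of $v$.
\end{lem}

\begin{proof}
By (G1), $\dot s_ix_i(\tau)u'\in U\dot s_ix_i(\tau+\xi)$ for $u'\in x_i(\xi)U_i$.
Hence the first assertion follows by descending induction on $j$.

For $v_0:=\dot w_0^{-1}v_\rho\in L(\rho)$, the case $j=0$ gives
\[ n(t)^{-1}v_0=n(p)^{-1}u^{-1}n(q)^{-1}v_0.\]
We compare the components of weight $w^{-1}\rho+\beta_j$. On the left we find
$-t_je_{\beta_j}v_0$, plus a polynomial in the $t_k$ with
$\hgt\beta_k<\hgt\beta_j$. Since $u^{-1}-1$ strictly raises weights, on the right
we find $-(q_j+p_j)e_{\beta_j}v_0$, plus a polynomial in the corresponding $q_k$
and $p_k$. As $(w^{-1}\rho)(\check\beta_j)<0$, we have $e_{\beta_j}v_0\ne0$. The
assertion follows by induction on the height.
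\end{proof}

\begin{thm}\label{thm:count}
Let $\lambda\in\fa^*$ and $\kappa\ge0$ satisfy $\lambda(\check\alpha_i)>0$ and
$\lambda(\check\alpha_i)+\kappa>1$ for all $i$. Then
\[ \sum_{\gamma\in B(F)\backslash G(F)}
e^{(\lambda+\rho)(H(\gamma g))-\kappa b_\gamma}<\infty.\]
\end{thm}

\begin{proof}
We may assume that $g=ua$ with $u\in U(\A)$ and $a\in T(\A)$, both trivial at
almost all places. We fix $w\in\cW$ and put $D:=D_w$ and $d:=[F:\mathbb Q]$. For
$t\in\A^\ell$ and $h\in G(\A)$, let
\[ f(t,h):=\exp\Big((\lambda+\rho)(H(X_0(t)h))-\kappa\sum_jb_j(t,h)\Big).\]

{\bf Step 1:} The integral $I(s):=\int_\A\|(1,t)\|^{-1-s}\,dt$ is finite and
decreasing for $s>1$. By \eqref{eq:rank1}, with $b$ as defined there,
\[ \int_\A e^{(\lambda+\rho)(H(\dot s_ix_i(t)h))-\kappa b}\,dt
=I(\lambda(\check\alpha_i)+\kappa)\,e^{(s_i\lambda+\rho)(H(h))}.\]
We integrate successively over $t_1,\ldots,t_\ell$, as in the
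Gindikin--Karpelevich formula, and obtain
\begin{equation}\label{eq:gk}
\int_{\A^\ell}f(t,a)\,dt=e^{(w^{-1}\lambda+\rho)(H_0)}
\prod_{\beta\in\Delta_{w^{-1}}}I(\lambda(\check\beta)+\kappa)
\le C^{\ell+1}e^{\lambda(wH_0)}.
\end{equation}

{\bf Step 2:} Let $p\in\A^\ell$ be integral at all finite places, with all
coordinates of ordinary absolute value at most $D^{-3}$ at the infinite places.
We claim that
\begin{equation}\label{eq:harn}
f(q,g)\le C^{\ell}f(q,gn(p))\quad\mbox{ for }\quad q\in F^\ell.
\end{equation}
By \eqref{eq:bj}, it suffices to show that $H(X_j(q)gn(p))-H(X_j(q)g)$ is bounded,
uniformly in $w$, $j$, $q$ and $p$. The finite places do not contribute because
$n(p_v)\in K_v$.

At an infinite place we use \eqref{eq:norm} for finitely many dominant $\mu$
spanning $\fa^*$. The vector $(X_j(q)g_v)^{-1}v_\mu$ only involves weights above
$w_j^{-1}\mu$. These have depth at most $\mu(\check\rho-w_j\check\rho)\le CD$,
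since $\Delta_{w_j}\subseteq\Delta_w$. Let $L'$ be the $U$-invariant sum of all
weight spaces of depth at most $CD$.

For $\beta\in\Delta_w$, the operator $e_\beta$ and its adjoint generate a copy of
$\mathfrak{sl}_2$. If a vector $z$ of weight $\eta$ lies $m$ steps below the top
of an irreducible $\mathfrak{sl}_2$-submodule, then
\[ \|e_\beta z\|^2=m(\eta(\check\beta)+m+1)\|z\|^2\]
for the Hermitian norm. On $L'$ we have $m\le CD$ and
$|\eta(\check\beta)|\le CD^2$, because $\hgt\check\beta\le C\hgt\beta\le CD$.
Hence $e_\beta$ has norm at most $CD^2$ on $L'$. As $\ell\le D$, the operators
$n(p_v)^{\pm1}$ have uniformly bounded norm on $L'$. This proves \eqref{eq:harn}.

{\bf Step 3:} Let $\cB_j\subseteq\A$ be the set of adeles that are integral at the
finite places and have absolute value at most
$\frac13D^{-3}\min(1,e^{-\beta_j(H_0)/d})$ at the infinite places. Put
$\cB_j':=\beta_j(a)\cB_j$. The difference of two elements of $\cB_j'$ has adelic
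norm less than $1$, so that $\cB_j'$ injects into $\A/F$. Its volume is
$cD^{-3d}\min(1,e^{\beta_j(H_0)})$. Only finitely many positive roots are negative
on $H_0$. Therefore $\cB':=\prod_j\cB'_j$ has volume at least $(cD^{-3d})^\ell$,
with a new constant $c$.

For $p\in\prod_j\cB_j$ we have $gn(p)=un(p')a$, where
$p_j'=\beta_j(a)p_j\in\cB'_j$. Lemma~\ref{lem:tri}, applied at each place, yields
an element $t(q,p')\in\A^\ell$ with
\[ f(q,gn(p))=f(t(q,p'),a).\]
By its triangular form, the map $p'\mapsto t(q,p')$ preserves the Haar measure.
Induction on the height also shows that $(q,p')\mapsto t(q,p')$ is injective on
$F^\ell\times\cB'$. We integrate \eqref{eq:harn} over $p'\in\cB'$, sum over $q$
and use \eqref{eq:gk}. This gives
\[ \sum_{q\in F^\ell}f(q,g)\le(CD^{3d})^{\ell}\int_{\A^\ell}f(t,a)\,dt
\le C\,(CD^{3d})^{\ell}\,e^{\lambda(wH_0)}.\]
The theorem now follows from (G2) and Lemma~\ref{lem:sum}.
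\end{proof}

\section{Cuspidal Eisenstein series}\label{sec:3}

We now apply the preceding results to the series \eqref{eq:eis}.

\subsection{Cuspidal sections}

We fix a normal subgroup $K'\subseteq K_f$ whose intersection with $M_L(\A_f)$ is
open for each spherical $L$, such as a principal congruence subgroup. We also fix
a finite-dimensional unitary representation $\tau$ of $K_\infty$ which is
continuous on each $K_\infty\cap M_L$. For $K'=K_f$ and trivial $\tau$, the
following definition yields the unramified series. We identify $A_J:=\exp\fa_J$
with a central subgroup of $M_J(F\otimes\R)$ in the usual way.

\begin{defn}\label{def:sec}
Let $J$ be spherical, and let $\Sigma$ be a finite set of infinitesimal characters
of $M_J(F\otimes\R)$. We write $\cA_J=\cA_J^\Sigma$ for the Banach space, with the
supremum norm, of all bounded functions $\varphi$ on
$U_J(\A)M_J(F)A_J\backslash G(\A)/K'$ with the following properties:
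\begin{description}
\item[\rm(i)] For $h\in G(\A)$, the function $k\mapsto\varphi(hk)$ on $K_\infty$
is a sum of matrix coefficients of $\tau$.
\item[\rm(ii)] For $k\in K$, the function $m\mapsto\varphi(mk)$ on $M_J(\A)$ is a
sum of cusp forms with infinitesimal characters in $\Sigma$.
\end{description}
The elements of these spaces are called {\it cuspidal sections}.
\end{defn}

\begin{rem}\label{rem:fin}
(a) Let $L\supseteq J$ be spherical. The functions $m\mapsto\varphi(mk)$ on
$M_L(\A)$, for $\varphi\in\cA_J$ and $k\in K$, have a common level, and their
archimedean types and infinitesimal characters lie in fixed finite sets. Hence
they span a finite-dimensional space of cuspidal sections for the parabolic
subgroup $P_J\cap M_L$ of $M_L$.

(b) Let $\chi_J(h):=\sup\{|\varphi(h)|:\varphi\in\cA_J,\ \|\varphi\|\le1\}$. We
use reduction theory and the rapid decay of cusp forms on $M_J$
(\cite[Ch.~I.2]{MW95}), together with (a) for $L=J$. They provide a system $\cR_J$
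of representatives of $P_J(F)\backslash G(F)$ such that, for $\gamma\in\cR_J$,
$j\in J$ and all $n$,
\begin{equation}\label{eq:decay}
\alpha_j(H(\gamma g))\ge-C\quad\mbox{ and }\quad
\chi_J(\gamma g)\le C_ne^{-n|x_\gamma-\pi_Jx_\gamma|}.
\end{equation}
In particular, $\rho_J(H(\gamma g))\ge-C$ on $\cR_J$.
\end{rem}

Godement's cone is the following open subset of $\Omega_J$:
\[ \cG_J:=\{\nu\in\fa_J^*:\ \nu(\check\alpha_i)>(\rho-\rho_J)(\check\alpha_i)
\mbox{ for }i\notin J\}.\]

\begin{prop}\label{prop:god}
The series \eqref{eq:eis} converges absolutely and locally uniformly on the tube
over $\cG_J$, both for $\varphi\in\cA_J$ and for the constant function
$\varphi=1$.
\end{prop}

\begin{proof}
Let $\nu\in\cG_J$. For small $\varepsilon>0$, the functional
$\lambda:=\nu+(1+\varepsilon)\rho_J$ satisfies $\lambda(\check\alpha_i)>1$ for all
$i\in I$. By \eqref{eq:decay}, the term of $\gamma\in\cR_J$ is at most
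$C\|\varphi\|e^{(\lambda+\rho)(H(\gamma g))}$. So Theorem~\ref{thm:count} applies
with $\kappa=0$. Local uniformity follows from the convexity of the exponential
function.
\end{proof}

\subsection{Elementary functional equations}

Let $\sigma\colon J\to J'$ be an elementary move, with
$L=J\cup\{k\}=J'\cup\{k'\}$. Let $\varpi$ and $\varpi'$ be the fundamental weights
of $L$ for $k$ and $k'$, taken in the span of the roots of $L$. Each
$\nu\in\fa^*_{J,\C}$ decomposes as
\[ \nu=\nu_L+s\varpi\quad\mbox{ with }\quad
\nu_L\in\fa_{L,\C}^*,\quad s=\nu(\check\alpha_k),\]
and then $\sigma\nu=\nu_L-s\varpi'$. We define $E^L_J(\varphi,\nu,h)$ as in
\eqref{eq:eis}, but with the sum over $P_J(F)\backslash P_L(F)$. Then
\[ E_J^L(\varphi,\nu,h)=e^{\nu_L(H(h))}E_J^L(\varphi,s\varpi,h).\]
For $h\in U_L(\A)mk$ with $m\in M_L(\A)$ and $k\in K$, this is the value at $m$ of
a maximal parabolic Eisenstein series on the reductive group $M_L$. The next
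theorem is the only result on the continuation of classical Eisenstein series
that we use.

\begin{thm}[Langlands, M\"uller]\label{thm:LM}
Fix a finite-dimensional space of cuspidal sections for $P_J\cap M_L$ which are
finite under the standard maximal compact subgroup. On this space, the series
$E_J^L$ and the intertwining operator $\cM(\sigma,s)$ extend meromorphically to
$s\in\C$, and
\begin{equation}\label{eq:LM}
E_J^L(\varphi,\nu,m)=E_{J'}^L(\cM(\sigma,s)\varphi,\sigma\nu,m).
\end{equation}
Moreover, there exist an entire function $q\ne0$ and an $n$ such that $q(s)$,
$q(s)\cM(\sigma,s)$ and, for each $\varphi$ and $m$, the function
$q(s)E_J^L(\varphi,s\varpi,m)$ are entire and $O(e^{|s|^n})$.
\end{thm}

The first part is due to Langlands (\cite{La76}, \cite[Ch.~IV]{MW95}), and the
finiteness of the order to M\"uller (\cite{Mu89,Mu00}).

For large $\Re s$, the operator $\cM(\sigma,s)$ is given by an integral over left
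translates by $(U_{J'}\cap M_L)(\A)$. This integral makes sense for
$\varphi\in\cA_J$ and commutes with right translations by $K$. By
Remark~\ref{rem:fin}(a), we thus obtain an entire family of bounded operators
\[ q(s)\cM(\sigma,s)\colon\cA_J^\Sigma\to\cA_{J'}^{\sigma\Sigma}\]
of norm $O(e^{|s|^n})$, and \eqref{eq:LM} holds on all of $G(\A)$.

\begin{prop}\label{prop:elem}
There exist a bounded convex open set $O\subseteq\fa_J^*$ meeting both $\cG_J$ and
$\sigma^{-1}\cG_{J'}$, and a holomorphic family of linear functionals
$\tilde E(\cdot,\nu)$ on $\cA_J$, defined on the tube over $O$, such that
\[ \tilde E(\varphi,\nu)=\begin{cases}
q(s)E(\varphi,\nu,g)&\mbox{ for }\Re\nu\in O\cap\cG_J,\\
E(q(s)\cM(\sigma,s)\varphi,\sigma\nu,g)&\mbox{ for }
\Re\nu\in O\cap\sigma^{-1}\cG_{J'}.\end{cases}\]
Its norm is $O(e^{|s|^{n'}})$ for some $n'$.
\end{prop}

\begin{proof}
Choose $s_0$ large. Then choose an open ball $O_L\subseteq\fa_L^*$ such that
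$\nu_L+s_0\varpi\in\cG_J$ and $\nu_L+s_0\varpi'\in\cG_{J'}$ for all $\nu_L$ in its
closure. We put $O:=O_L+(-s_0,s_0)\varpi$.

Let $n'>n$ be a multiple of $4$. For $h\in G(\A)$, the entire function
\[ s\mapsto e^{-s^{n'}}q(s)E_J^L(\varphi,s\varpi,h)\]
is bounded on the strip $|\Re s|\le s_0$. We estimate it by absolute convergence
on the line $\Re s=s_0$. On the line $\Re s=-s_0$ we do the same after applying
\eqref{eq:LM}. The Phragm\'en--Lindel\"of principle then shows that, in the strip,
\[ |q(s)E_J^L(\varphi,s\varpi,h)|\le C\|\varphi\|e^{|s|^{n'}}
\big(E_J^L(1,s_0\varpi,h)+E_{J'}^L(1,s_0\varpi',h)\big),\]
where $C$ does not depend on $h$. By Proposition~\ref{prop:god} for the constant
function, the series
\[ \tilde E(\varphi,\nu):=\sum_{\gamma\in P_L(F)\backslash G(F)}
q(s)E_J^L(\varphi,\nu,\gamma g)\]
converges normally on the tube over $O$ and satisfies the asserted bound. The two
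formulas follow from \eqref{eq:LM} by rearranging absolutely convergent series.
\end{proof}

\subsection{Growth in a given direction}

We attach to the space $\cA_J$ the following positive measure on $Y_J$:
\[ N:=\sum_{\gamma\in\cR_J}\chi_J(\gamma g)\,e^{(\rho-\rho_J)(H(\gamma g))}\,
\delta_{\pi_Jx_\gamma}.\]
For $0\ne y\in Y_J$, its {\it growth in the direction $y$} is
\[ h_N(y):=\inf_{O}\ \limsup_{t\to\infty}\frac1t\log N(tO)\in[-\infty,\infty],\]
where $O$ runs through the neighborhoods of $y$. The function $h_N$ is upper
semicontinuous.

\begin{prop}\label{prop:growth}
We have $N(\{|y|\le t\})\le Ce^{2t}$, and the following assertions hold:
\begin{description}
\item[\rm(i)] If $y\notin V_+$ or $(y,y)<0$, then $h_N(y)=-\infty$.
\item[\rm(ii)] If $(y,y)=0$, then $h_N(y)\le0$.
\end{description}
\end{prop}

\begin{proof}
Put $m_\gamma:=e^{\rho(H(\gamma g))}$. As $x_\gamma\in V_+$, we have
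$\rho(x_\gamma)=|x_\gamma|$. We apply Theorem~\ref{thm:count} with
$(\lambda,\kappa)=(2\rho,0)$ and with $(\lambda,\kappa)=(\eta\rho,1)$. This gives
\begin{equation}\label{eq:two}
\sum_{\gamma\in\cR_J}m_\gamma e^{-2|x_\gamma|}<\infty\quad\mbox{ and }\quad
\sum_{\gamma\in\cR_J}m_\gamma e^{-\eta|x_\gamma|-b_\gamma}<\infty
\quad\mbox{ for all }\eta>0.
\end{equation}
By \eqref{eq:decay}, the mass which $\gamma$ contributes to $N$ is at most
\begin{equation}\label{eq:mass}
C_nm_\gamma e^{-n|x_\gamma-\pi_Jx_\gamma|}
\le C_nm_\gamma e^{-2|x_\gamma|}\,e^{2|\pi_Jx_\gamma|}\,
e^{-(n-2)|x_\gamma-\pi_Jx_\gamma|}.
\end{equation}
For $n=2$ we obtain the first assertion.

Let $O$ be the ball of radius $\eta<1$ around $y$, and consider the $\gamma$ with
$\pi_Jx_\gamma\in tO$. By \eqref{eq:two} and \eqref{eq:mass}, those with
$|x_\gamma-\pi_Jx_\gamma|\ge\eta t$ contribute $O(e^{-pt})$ to $N(tO)$, for every
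$p$. The remaining ones satisfy $|x_\gamma/t-y|\le2\eta$.

(i) If $\eta$ is small and $t$ is large, then Theorem~\ref{thm:loc} shows that
there are no remaining $\gamma$.

(ii) The remaining $\gamma$ satisfy $(x_\gamma,x_\gamma)\le C\eta t^2$. By
Theorem~\ref{thm:loc}, this implies $b_\gamma\le C\sqrt\eta\,t+C$, where $C$ does
not depend on $\eta$. The second sum in \eqref{eq:two} now shows that they
contribute $O(e^{C\sqrt\eta\,t})$. Since $\eta$ is arbitrary, $h_N(y)\le0$.
\end{proof}

\subsection{The continuation theorem}

\begin{thm}\label{thm:main}
Let $J\subseteq I$ be spherical, let $\varphi\in\cA_J$ be a cuspidal section, and
let $g\in G(\A)$ satisfy $H(g)\in\cT^0$. Then the following assertions hold:
\begin{description}
\item[\rm(i)] $E(\varphi,\nu,g)$ extends from the tube over $\cG_J$ to a
meromorphic function on the tube over $\Omega_J$. Its poles lie on a locally
finite family of hyperplanes of the form $\nu(\check\beta)=\mathrm{const}$, where
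$\beta$ is a root.
\item[\rm(ii)] For every elementary move $\sigma\colon J\to J'$, associated with
$k\notin J$, we have
\[ E(\varphi,\nu,g)=
E\big(\cM(\sigma,\nu(\check\alpha_k))\varphi,\,\sigma\nu,\,g\big)\]
on the tube over $\Omega_J$.
\end{description}
\end{thm}

\begin{proof}
(i) The function
\begin{equation}\label{eq:lap}
\cL(\varphi,\nu):=e^{-\nu(H^+)}E(\varphi,\nu,g)
=\sum_{\gamma\in\cR_J}\varphi(\gamma g)\,e^{(\rho-\rho_J)(H(\gamma g))}\,
e^{-\nu(\pi_Jx_\gamma)}
\end{equation}
depends only on the restriction of $\nu$ to $Y_J$. The same is true for the
conditions defining $\cG_J$ and $\Omega_J$, for the function
$e^{-\nu(H^+)}\tilde E(\varphi,\nu)$, and for $w\nu-\nu$ with $w\in\cW$. We
therefore regard $\nu$ as an element of $Y_{J,\C}^*$. Fix $\nu_0\in\Omega_J$.

{\bf Step 1: Choice of chains.} For a chain $\bc$ starting in $J$, let $N_\bc$ be
the measure attached to the space of sections at its end. We claim that, for each
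$y\in Y_J$ with $|y|=1$, there exists a chain with
\begin{equation}\label{eq:good}
h_{N_\bc}(w_\bc y)<\nu_0(y).
\end{equation}
If $y\notin Z$, then Proposition~\ref{prop:chain} provides a chain with
$w_\bc y\notin V_+$, and the left hand side is $-\infty$ by
Proposition~\ref{prop:growth}(i). If $y\in Z$, we take the empty chain. By
Lemma~\ref{lem:neg}, either $(y,y)<0$, and the left hand side is again $-\infty$,
or $y\in Z_0\cap\fa_J$. In the latter case $h_N(y)\le0<\nu_0(y)$ by
Proposition~\ref{prop:growth}(ii) and \eqref{eq:omega}.

For a fixed chain, \eqref{eq:good} is an open condition on $y$. Hence a finite set
$\mathcal C$ of chains suffices for all $y$.

{\bf Step 2: Smoothing.} For a chain $\bc=(\sigma_1,\ldots,\sigma_m)$, we put
$\theta_n:=\sigma_n\cdots\sigma_1$. Let $k_n$ and $q_n$ be the index and the entire
function belonging to $\sigma_n$, and let
$z_n(\nu):=(\theta_{n-1}\nu)(\check\alpha_{k_n})$. We define the non-zero entire
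function
\[ P(\nu):=\prod_{\bc\in\mathcal C}\prod_nq_n(z_n(\nu)).\]
We also put $\psi(\nu):=\exp(-\sum_i\nu_i^{\,p_0})$, where the $\nu_i$ are real
linear coordinates on $Y_J^*$. Here $p_0$ is a multiple of $4$ that exceeds the
finitely many exponents $n'$ which Proposition~\ref{prop:elem} attaches to the
moves in $\mathcal C$. On tubes over bounded sets, we have
$|\psi(\nu)|\le C\exp(-c\|\Im\nu\|^{p_0})$. This justifies all shifts of contours
below.

For $y\in Y_J$ and $\mu\in\cG_J$, let
\[ \Theta(y):=\int_{\Re\nu=\mu}\psi(\nu)P(\nu)\cL(\varphi,\nu)\,e^{\nu(y)}\,
d\Im\nu.\]
This does not depend on $\mu$, so that $|\Theta(y)|\le C_\mu\|\varphi\|e^{\mu(y)}$
for all $\mu\in\cG_J$. By Fourier inversion, with a suitably normalized measure,
\begin{equation}\label{eq:inv}
\psi(\nu)P(\nu)\cL(\varphi,\nu)=\int_{Y_J}\Theta(y)e^{-\nu(y)}\,dy
\quad\mbox{ for }\quad\Re\nu\in\cG_J.
\end{equation}

{\bf Step 3: Shifting along a chain.} Fix $\bc\in\mathcal C$. For $0\le n\le m$, we
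put
\[ \Phi_n(\nu):=e^{(\theta_n\nu-\nu)(H^+)}P(\nu)\,
\cM(\sigma_n,z_n(\nu))\cdots\cM(\sigma_1,z_1(\nu))\varphi\in\cA_{J_n}.\]
This is an entire function of order less than $p_0$, with bounds proportional to
$\|\varphi\|$. For $n<m$, the same is true for
$\Phi_n(\nu)/q_{n+1}(z_{n+1}(\nu))$. We claim that
\begin{equation}\label{eq:shift}
\Theta(y)=\int_{\Re\nu=\mu}\psi(\nu)\,\cL(\Phi_n(\nu),\theta_n\nu)\,e^{\nu(y)}\,
d\Im\nu\quad\mbox{ for }\quad\mu\in\theta_n^{-1}\cG_{J_n}.
\end{equation}
For $n=0$ this is the definition. To pass from $n$ to $n+1$, we apply
Proposition~\ref{prop:elem} for the move $\sigma_{n+1}$ to the section
$\Phi_n(\nu)/q_{n+1}(z_{n+1}(\nu))$. It continues the integrand holomorphically to
the tube over $\theta_n^{-1}O$. Over $\theta_{n+1}^{-1}\cG_{J_{n+1}}$, the
continuation is the integrand for $n+1$. So \eqref{eq:shift} follows from Cauchy's
theorem.

For $n=m$ we insert the absolutely convergent series \eqref{eq:lap} into
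\eqref{eq:shift} and integrate term by term. Up to the factor
$e^{(\rho-\rho_{J_m})(H(\gamma g))}$, the term of $\gamma$ is the integral of the
entire function
\[ \psi(\nu)\,\Phi_m(\nu)(\gamma g)\,e^{\nu(y-y_\gamma)},\qquad
y_\gamma:=w_\bc^{-1}\pi_{J_m}x_\gamma.\]
Given $p>0$, we move its contour to a real part $\mu$ of dual norm $p$ with
$\mu(y-y_\gamma)=-p|y-y_\gamma|$. Since
$|\Phi_m(\nu)(\gamma g)|\le\|\Phi_m(\nu)\|\chi_{J_m}(\gamma g)$, we arrive at
\begin{equation}\label{eq:convol}
|\Theta(y)|\le C_p\|\varphi\|\int e^{-p|y-w_\bc^{-1}y'|}\,dN_\bc(y')
\quad\mbox{ for all }\quad p>0.
\end{equation}

{\bf Step 4: Conclusion.} Let $|y_0|=1$. Choose $\bc\in\mathcal C$ and $a\in\R$
with $h_{N_\bc}(w_\bc y_0)<a<\nu_0(y_0)$. Then there is an $\eta>0$ such that the
ball $O$ of radius $2\eta$ around $y_0$ satisfies $N_\bc(t\,w_\bc O)\le Ce^{at}$
for $t\ge1$, and $\nu_0>a+\eta$ on $O$.

Let $|y/t-y_0|<\eta$. In \eqref{eq:convol}, the points $y'\in t\,w_\bc O$
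contribute $O(e^{at})$. All other points satisfy $|y-w_\bc^{-1}y'|\ge\eta t$. By
the first assertion of Proposition~\ref{prop:growth}, they contribute
$O(e^{Ct-p\eta t/2})$ for large $p$, with $C$ independent of $p$. For sufficiently
large $p$, this is also $O(e^{at})$. As the unit sphere is compact, there is an
$\varepsilon>0$ with
\[ |\Theta(y)|\le C\|\varphi\|\,e^{\nu_0(y)-\varepsilon|y|}
\quad\mbox{ for all }\quad y\in Y_J.\]

Therefore the integral in \eqref{eq:inv} converges absolutely on the tube over a
convex open set containing $\cG_J$ and $\nu_0$. There it defines a holomorphic
family of bounded linear functionals in $\varphi$. Dividing by $\psi P$, we obtain
a meromorphic continuation of $\cL(\varphi,\cdot)$ to this tube. Since $\psi$ has
no zeros, its poles are among the zeros of $P$, which have the asserted form. Any
two of these convex sets intersect in a convex set containing $\cG_J$. So the
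continuations for different $\nu_0$ agree, and (i) follows.

(ii) We have $\sigma\Omega_J=\Omega_{J'}$, and the continuation in (i) is a
meromorphic family of bounded linear functionals. Hence both sides of the equation
are meromorphic on the tube over $\Omega_J$. The set $O\cap\Omega_J$, with $O$ from
Proposition~\ref{prop:elem}, is convex and meets both $\cG_J$ and
$\sigma^{-1}\cG_{J'}$. On the tube over this set, both sides therefore coincide
with $\tilde E(\varphi,\nu)/q(s)$. Now (ii) follows from the identity theorem.
\end{proof}

\begin{rem}
Composing elementary moves, we obtain a functional equation for each chain. Since
\eqref{eq:eis} is left invariant under $G(F)$, the theorem also holds for all
$G(F)$-translates of the elements $g$ considered here.
\end{rem}

\begin{ex}\label{ex:all}
If $Z_0\cap\fa_J=\{0\}$, then $E(\varphi,\nu,g)$ is meromorphic on the whole
parameter space. This happens for the indefinite Cartan matrix
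\[ \begin{pmatrix}2&0&-3\\0&2&-3\\-3&-3&2\end{pmatrix}\]
and the non-maximal spherical subset $J=\{1\}$. Indeed, a non-zero element of
$V_+\cap\fa_J$ is either a multiple of $\check\alpha_2$, which is not isotropic, or
a positive multiple of $x=3\check\alpha_1+t\check\alpha_2+2\check\alpha_3$ with
$t\ge0$. If $x\in Z$, then $s_2x\in V_+$ forces $t\le6$, and then
$(x,x)=2t^2-12t-10<0$. Hence these series are meromorphic on $\C^2$, although the
Weyl group is infinite and its Tits cone is a proper cone.
\end{ex}

\begin{prob}
We do not claim that $\Omega_J$ is always the largest possible domain. For the
maximal parabolic subgroups of loop groups treated in \cite{GMP17}, it is a half
space, whereas the unramified series are entire. For which $J$ is the boundary of
the tube over $\Omega_J$ a natural boundary?
\end{prob}

\end{document}
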